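\documentclass{amsart}

\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\cc}{\mathcal{C}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}

\newcommand{\refT}[1]{Theorem~\ref{#1}}
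\newcommand{\refL}[1]{Lemma~\ref{#1}}
\newcommand{\refS}[1]{Section~\ref{#1}}
\newcommand{\refOb}[1]{Observation~\ref{#1}}

\title{Coloring the intersection of two matroids with no extra colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berger and Guo [Coloring the intersection of two matroids, {\em Proc. Amer. Math. Soc.} \textbf{153}] bounded the chromatic number of the intersection of two matroids by the sum of their chromatic numbers. According to a conjecture of Aharoni and Berger, when the two numbers differ the larger one alone suffices. We prove that $\chi(\cm\cap\cn)=\chi(\cm)$ whenever $\chi(\cm)\ge\chi(\cn)+C\sqrt{\chi(\cn)}$, where $\cm$ is an arbitrary matroid, $\cn$ is any matroid representable in characteristic zero, and $C$ is an absolute constant.

The proof combines an argument of Borsuk--Ulam type for $\cm$ with a new theorem on decomposable tensors in positive characteristic for $\cn$.
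\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{complex} on a finite \emph{ground set} $V$ is a nonempty family of subsets of $V$ that is closed under taking subsets. All our complexes contain every singleton of their ground set.

\begin{definition}
A complex $\cm$ is a matroid if for every $X\subseteq V$ the maximal subsets of $X$ belonging to $\cm$ have the same size $\rk_\cm(X)$. It is representable over a field if there are vectors $(u_v)_{v\in V}$ over that field such that $\cm$ consists of the sets indexing linearly independent vectors.
\end{definition}

For example, graphic, cographic, regular and transversal matroids, as well as gammoids, are representable over the reals.

\begin{definition}
The chromatic number $\chi(\cc)$ of a complex $\cc$ is the least number of members of $\cc$ that cover its ground set.
\end{definition}

For two matroids on the same ground set, clearly $\chi(\cm\cap\cn)\ge\max(\chi(\cm),\chi(\cn))$. Equality holds for partition matroids, by K\H{o}nig's edge-coloring theorem, and more generally when both matroids are strongly base orderable~\cite{DM}. Rota's basis conjecture asserts equality in another special case. Equality can fail, but the following conjecture (see~\cite{AB} and~\cite[Conjecture 1.11]{ABJKZ}) says that it never fails when the two chromatic numbers are different.

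\begin{conj}[Aharoni--Berger]\label{conj:AB}
Any two matroids $\cm$ and $\cn$ on a common ground set satisfy
\[\chi(\cm\cap\cn)\le\max\big(\chi(\cm),\;\chi(\cn)+1\big).\]
\end{conj}

Aharoni and Berger~\cite{AB} obtained the upper bound $2\max(\chi(\cm),\chi(\cn))$, and the case $\chi(\cm)=\chi(\cn)=2$ was settled in~\cite{ABZ}. Berger and Guo~\cite{BG} proved that
\[\chi(\cm\cap\cn)\le\chi(\cm)+\chi(\cn).\]
This was recently lowered by one, by Arndt, Geelen and Swamy~\cite{AGS} when one of the matroids is representable, and by Aharoni, Berger, Jo\'o, Kotlar and Ziv~\cite{ABJKZ} in general. In~\cite{AMPSZ} the bound $(1+\varepsilon)\max(\chi(\cm),\chi(\cn))$ is proved when the maximum is large in terms of $\varepsilon$ and $|V|$. For the asymptotic form of Rota's conjecture, see~\cite{MS}.

Our main result gives the exact value.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. If $\cm$ and $\cn$ are matroids on a common ground set and $\cn$ is representable over a field of characteristic zero, then
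\[\chi(\cm\cap\cn)\le\max\Big(\chi(\cm),\;\chi(\cn)+C\sqrt{\chi(\cn)}\Big).\]
\end{thm}

Thus for such $\cn$, Conjecture~\ref{conj:AB} holds for every matroid $\cm$ with $\chi(\cm)\ge\chi(\cn)+C\sqrt{\chi(\cn)}$. In particular, for two real or complex matroids it holds for all but $O(K^{3/2})$ of the $K^2$ pairs of chromatic numbers up to $K$. There is no restriction on the ranks or on $|V|$. We do not settle the conjecture when the two numbers are closer than this, nor for general $\cn$.

\refT{thm:main} is deduced from two statements about primes. The first is an explicit version of it.

\begin{thm}\label{thm:prime}
Let $p$ be a prime, and let $\cn$ be representable over a field of characteristic $0$ or $p$, with $\chi(\cn)\le p-2\sqrt p-1$. Then every matroid $\cm$ on the same ground set satisfies
\[\chi(\cm\cap\cn)\le\max(\chi(\cm),\,p).\]
\end{thm}

The second needs no representability. It says that two matroids can be colored so that the two colors of each element are equal or consecutive.

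\begin{thm}\label{thm:step}
Let $p$ be a prime, and let $\cm,\cn$ be matroids on $V$ with $\chi(\cm),\chi(\cn)\le p$. Then $V$ has partitions $(X_i)_{i\in\Z/p}$ and $(Y_i)_{i\in\Z/p}$ such that $X_i\in\cm$, $Y_i\in\cn$ and $X_i\subseteq Y_{i-1}\cup Y_i$ for every $i$.
\end{thm}

The paper is organized as follows. \refS{sec:reductions} contains notation and two reductions. In \refS{sec:top} we define essential cycles, and show that the support of each of them contains a proper coloring of $\cm$ (see \refT{thm:top}); this gives \refT{thm:step}. In \refS{sec:tensor} we study the orbit of a decomposable tensor under the symmetric group (see \refT{thm:tensor}). In \refS{sec:relation} we use this to find an essential cycle supported on proper colorings of $\cn$, which gives \refT{thm:prime}. \refT{thm:main} is proved in \refS{sec:proof}.

\section{Notation and two reductions}\label{sec:reductions}

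We write $\cm[X]$ for the restriction of $\cm$ to $X$, and $\cl(X)$ for the closure of $X$. A coloring of $V$ is \emph{$\cm$-proper} if all its color classes belong to $\cm$. Color classes, and parts of partitions, may be empty. By Edmonds' theorem~\cite{Edmonds},
\begin{equation}\label{eq:edmonds}
\chi(\cm)\le k\quad\text{if and only if}\quad |X|\le k\rk_\cm(X)\text{ for every }X\subseteq V.
\end{equation}
By the matroid union theorem, the unions of $b$ members of $\cm$ form a matroid, which we denote by $\cm^{(b)}$.

The first reduction lets us work with one convenient number of colors. The argument is that of Fellows~\cite{Fellows} for strong colorings of graphs.

\begin{lem}\label{lem:monotone}
Let $q\ge1$, and suppose that every union of $q$ members of $\cm$ is a union of $q$ members of $\cm\cap\cn$. Then $\chi(\cm\cap\cn)\le\max(\chi(\cm),q)$.
\end{lem}

\begin{proof}
It suffices to show that the hypothesis passes from $q$ to $q+1$. Let $A_1,\dots,A_{q+1}\in\cm$. Write $A_1\cup\dots\cup A_q=B_1\cup\dots\cup B_q$ with $B_i\in\cm\cap\cn$. Keep $B_1$, and apply the hypothesis again to $B_2\cup\dots\cup B_q\cup A_{q+1}$.
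\end{proof}

The second reduction changes the characteristic. It is an application of the standard construction of valuated matroids~\cite{DW}.

\begin{lem}\label{lem:modp}
Let $\cn$ be representable in characteristic zero, and let $p$ be a prime. Then there is a matroid $\cn'\subseteq\cn$ on the same ground set, representable in characteristic $p$, with $\chi(\cn')=\chi(\cn)$.
\end{lem}

\begin{proof}
Let $k=\chi(\cn)$ and $r=\rk_\cn(V)$. Every finitely generated field of characteristic zero embeds in $\overline{\Q}_p$, so $\cn$ is represented by vectors $u_v\in\overline{\Q}_p^{\,r}$. This field has a valuation with value group $\Q$ and residue field $\overline{\F}_p$. After adding copies of some vectors, to be deleted at the end, we may assume that $V$ is a disjoint union of $k$ bases.

For a base $B$, let $\nu(B)$ be the valuation of $\det(u_v)_{v\in B}$. Consider the linear program
\[\text{minimize }\sum_B y_B\,\nu(B)\quad\text{subject to}\quad y\ge0\ \text{ and }\ \sum_{B\ni v}y_B=1\text{ for every }v\in V.\]
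It is feasible, and every feasible $y$ has $\sum_By_B=k$. Fix an optimal $y$. By duality there is $w\in\Q^V$ with $\sum_{v\in B}w_v\le\nu(B)$ for every base $B$, with equality when $y_B>0$. Dividing each $u_v$ by a scalar of valuation $w_v$, we may assume that $\nu(B)\ge0$ for all $B$, with equality when $y_B>0$.

Take coordinates with respect to one base with $y_B>0$. This does not change $\nu$, and by Cramer's rule all coordinates now have nonnegative valuation. Let $\cn'$ be represented by the images of the vectors in $\overline{\F}_p^{\,r}$. Then $\cn'\subseteq\cn$, and $B\in\cn'$ whenever $y_B>0$. Hence
\[|X|=\sum_By_B|B\cap X|\le k\rk_{\cn'}(X)\]
for every $X\subseteq V$, and~\eqref{eq:edmonds} completes the proof.
\end{proof}

\section{Essential cycles}\label{sec:top}

In Sections~\ref{sec:top}--\ref{sec:relation}, $p$ is a prime and $\F$ is an algebraically closed field of characteristic $p$. The colors are the elements of $\F_p$, and the group $G=\Z/p$ acts on colorings by adding a constant to all colors.

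Let $A$ be the space of functions $\F_p\to\F$ whose values sum to zero. It has the basis $1,x,\dots,x^{p-2}$. A \emph{cycle on $V$} is an element of $Z(V)=A^{\otimes V}$, that is, a function $z:\F_p^V\to\F$ that sums to zero whenever one coordinate varies and the others are fixed. Equivalently, $z$ is given by a polynomial of degree at most $p-2$ in each variable.

The name has the following meaning. Let $Y$ be the complex on $V\times\F_p$ whose faces are the partial colorings of $V$, and let $n=|V|$. It is the join of $n$ discrete sets, so
\begin{equation}\label{eq:acyclic}
\tilde H_i(Y,\F)=0\quad\text{for }i\le n-2.
\end{equation}
If the faces are oriented by a fixed order on $V$, then $Z(V)$ is the space of $(n-1)$-dimensional cycles of $Y$.

\begin{definition}
A cycle $z$ is essential if it is $G$-invariant and $\lambda(z)\ne0$ for some $G$-invariant linear functional $\lambda:Z(V)\to\F$.
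\end{definition}

Write $\Delta(x_1,\dots,x_m)=\prod_{i<j}(x_j-x_i)$.

\begin{obs}\label{ob:essential}
The following cycles are essential:
\begin{enumerate}[(i)]
\item a product of essential cycles on disjoint sets;
\item the polynomial $\Delta(x_1,\dots,x_{p-1})$;
\item the function $e(x,y)=\mathbf 1[x=y]-\mathbf 1[x=y+1]$.
\end{enumerate}
\end{obs}

\begin{proof}
All three are invariant cycles, so we only have to supply the functionals. For (i), take the tensor product of the functionals of the factors.

For (ii), let $\lambda(f_1\otimes\dots\otimes f_{p-1})$ be the determinant of $f_1,\dots,f_{p-1}$ in the basis $1,x,\dots,x^{p-2}$. It is invariant because $G$ acts on $A$ by unipotent matrices. Expanding the Vandermonde determinant gives $\lambda(\Delta)=(p-1)!\ne0$.

For (iii), order $\F_p$ as $0<1<\dots<p-1$, and let $\lambda(z)=\sum_{x\le y}z(x,y)$. We have
\[\mathbf 1[x+1\le y+1]-\mathbf 1[x\le y]=\mathbf 1[x=p-1]-\mathbf 1[y=p-1],\]
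and cycles are orthogonal to functions of one variable. So $\lambda$ is invariant, and $\lambda(e)=p-1\ne0$.
\end{proof}

The cycle in (ii) is, up to a scalar, the fundamental cycle of the $(p-1)\times p$ chessboard complex. The number $(p-1)!$ plays the same role in the colored Tverberg theorem of Blagojevi\'c, Matschke and Ziegler~\cite{BMZ}. The next theorem is proved by applying the argument of Dold's theorem~\cite{Dold} to the closure operator of a matroid.

\begin{thm}\label{thm:top}
Let $z$ be an essential cycle on $V$, and let $\cm$ be a matroid on $V$ with $\chi(\cm)\le p$. Then $z(c)\ne0$ for some $\cm$-proper coloring $c$.
\end{thm}

\begin{proof}
We may assume that $V\neq\emptyset$. We reduce the theorem to the case of strict inequalities in~\eqref{eq:edmonds}.

\begin{claim}
The theorem holds if $|X|<p\rk_\cm(X)$ for every nonempty $X\subseteq V$.
\end{claim}

Granting the claim, take the direct sum of $p+1$ copies of $\cm$, and let $\rho$ be its rank function. Let $\cm^+$ be the matroid with rank function $\min(|X|,\rho(X)+1)$. Its members are the sets that become independent in the direct sum after the removal of at most one element. By~\eqref{eq:edmonds}, $\cm^+$ satisfies the hypothesis of the claim. The product of $p+1$ copies of $z$ is essential, so it is nonzero at some $\cm^+$-proper coloring. Each of the $p$ color classes is dependent in at most one copy of $\cm$. Hence on some copy the coloring is $\cm$-proper, and $z$ is nonzero at it.
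\end{proof}

\begin{proof}[Proof of the claim]
Suppose that $z$ vanishes at all $\cm$-proper colorings. Then $z$ is a cycle of the subcomplex $K$ obtained from $Y$ by deleting the $(n-1)$-dimensional faces that are $\cm$-proper.

To a nonempty face of $K$ with color classes $(I_i)_{i\in\F_p}$ assign the tuple $(\cl(I_i))_{i\in\F_p}$. Order the resulting tuples by coordinatewise inclusion, and let $L$ be the complex of chains in this order. The sum $\sum_i\rk_\cm(I_i)$ lies between $1$ and $n-1$, and it strictly increases along a chain. Therefore
\[\dim L\le n-2.\]
The group $G$ shifts the tuples cyclically. A fixed tuple would give $p$ disjoint sets with the same nonempty closure $F$, so that $|F|\ge p\rk_\cm(F)$, contrary to the hypothesis. An order-preserving map that fixes a chain fixes each of its members, so $G$ acts freely on the nonempty faces of $L$. The same is true for $K$.

We use augmented chain complexes with coefficients in $\F$. Those of $K$ and $L$ consist of free $\F G$-modules in degrees $i\ge0$. Our assignment is a simplicial map from the barycentric subdivision of $K$ to $L$, so it induces an equivariant chain map $C(K)\to C(L)$. By freeness and~\eqref{eq:acyclic}, the identity in degree $-1$ extends, degree by degree, to an equivariant chain map $C(L)\to C(Y)$. The composition $f:C(K)\to C(Y)$ vanishes in degree $n-1$.

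Let $\iota:C(K)\to C(Y)$ be the inclusion. Again by freeness and~\eqref{eq:acyclic}, there are equivariant maps $h:C_i(K)\to C_{i+1}(Y)$ for $i\le n-2$, zero for $i<0$, such that $\iota-f=\partial h+h\partial$ in these degrees. Define $\theta=\iota-h\partial$ on $C_{n-1}(K)$. Then
\[\partial\theta=\iota\partial-(\iota-f-h\partial)\partial=f\partial=\partial f=0.\]
So $\theta$ is an equivariant map from $C_{n-1}(K)$ to $Z(V)$, and $\theta(z)=z$.

Being an invariant element of a free module, $z$ equals $\sum_{g\in G}gy$ for some $y\in C_{n-1}(K)$. For every invariant functional $\lambda$ on $Z(V)$ we get
\[\lambda(z)=\sum_{g\in G}\lambda\big(g\,\theta(y)\big)=p\,\lambda(\theta(y))=0,\]
so $z$ is not essential, a contradiction.
\end{proof}

\begin{proof}[Proof of \refT{thm:step}]
Place $\cm$ and $\cn$ on disjoint copies of $V$, with variables $x_v$ and $y_v$ respectively. Apply \refT{thm:top} to their direct sum and to the essential cycle $\prod_{v\in V}e(x_v,y_v)$. We obtain an $\cm$-proper coloring $x$ and an $\cn$-proper coloring $y$ with $x_v-y_v\in\{0,1\}$ for every $v$. Their color classes are the required partitions.
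\end{proof}

\section{The orbit of a decomposable tensor}\label{sec:tensor}

Let $U$ be a vector space of dimension $r\ge1$ over $\F$, let $u_1,\dots,u_s$ be a list of nonzero vectors in $U$, and let $n\ge s$. For a subspace $F$, write $g(F)$ for the number of indices $i$ with $u_i\in F$. The symmetric group $\fS_n$ acts on $U^{\otimes n}$ by permuting the factors. Let
\[W\subseteq U^{\otimes n}\]
be the span of the tensors $w_1\otimes\dots\otimes w_n$ in which $u_1,\dots,u_s$ occur at $s$ distinct positions, the other factors being arbitrary.

\begin{definition}
Let $1\le d\le p-2$. An $\F\fS_n$-module $D$ is $d$-thin if, for every set of $d+1$ letters, the sum of all permutations of these letters acts on $D$ as zero.
\end{definition}

A quotient of a $d$-thin module is $d$-thin. Since $(d+1)!\ne0$ in $\F$, no nonzero vector of a $d$-thin module is fixed by all permutations of some $d+1$ letters.

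The goal of this section is the following theorem. In characteristic zero the analogous statement holds already for $d=k$, as a consequence of Gamas's theorem~\cite{Gamas}. Here semisimplicity is not available, and we need some room on both sides of $d$.

\begin{thm}\label{thm:tensor}
Let $k<d$ be positive integers with
\begin{equation}\label{eq:room}
(d-k)(p-1-d)\ge p.
\end{equation}
Suppose that $g(F)\le k\dim F$ for every subspace $F$, and let $n=dr$. Then $\Hom_{\fS_n}(U^{\otimes n}/W,\,D)=0$ for every $d$-thin module $D$.
\end{thm}

We will resolve $U^{\otimes n}/W$ by permutation modules, and then show that the relevant cohomology groups of these modules vanish.

Consider the polynomial ring $S=\Sym(U\otimes\F^n)$. For a subspace $F\subseteq U$, let $I_F$ be the ideal generated by $F\otimes\F^n$. By a \emph{flat} we mean a nonzero subspace spanned by some of the $u_i$. For a chain $\tau$ of flats define
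\[J_\emptyset=\prod_{i=1}^sI_{\langle u_i\rangle}\qquad\text{and}\qquad J_\tau=\sum_{F\in\tau}I_F^{\,g(F)}\quad\text{if }\tau\ne\emptyset.\]
If $\tau\subseteq\tau'$ then $J_\tau\subseteq J_{\tau'}$. The quotient maps, with the signs of the simplicial coboundary, therefore form a cochain complex
\begin{equation}\label{eq:complex}
0\to S/J_\emptyset\to\bigoplus_{|\tau|=1}S/J_\tau\to\bigoplus_{|\tau|=2}S/J_\tau\to\cdots\to\bigoplus_{|\tau|=r}S/J_\tau\to0.
\end{equation}

We use two known facts on Castelnuovo--Mumford regularity, both valid in every characteristic. A product of $s$ nonzero ideals generated by linear forms has regularity $s$ (Conca and Herzog~\cite[Theorem 3.1]{CH}). A strongly stable monomial ideal generated in degrees at most $s$ has regularity at most $s$ (Eliahou and Kervaire~\cite{EK}).

\begin{lem}\label{lem:exact}
The complex~\eqref{eq:complex} is exact.
\end{lem}

\begin{proof}
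We use induction on $s$. For $s=0$ all terms vanish. Let $s\ge1$. We may assume that the $u_i$ span $U$, since enlarging $U$ only adjoins variables to $S$, which preserves exactness.

Let $\mathfrak p\ne I_U$ be a prime ideal. Then $U_0=\{u\in U: u\otimes\F^n\subseteq\mathfrak p\}$ is a proper subspace, and $I_F$ becomes the unit ideal in $S_{\mathfrak p}$ whenever $F\not\subseteq U_0$. So~\eqref{eq:complex} has the same localization at $\mathfrak p$ as the complex built from the shorter list of those $u_i$ that lie in $U_0$. By induction this localization is exact. Hence~\eqref{eq:complex} defines an exact complex of sheaves on the projective space $\operatorname{Proj}S$.

For $\tau\neq\emptyset$, choose a basis of $U$ in which each member of $\tau$ is spanned by an initial segment. Then $J_\tau$ is a sum of powers of ideals generated by initial segments of the variables, so it is strongly stable, and it is generated in degrees at most $s$. By the two facts above, every term of~\eqref{eq:complex} has regularity at most $s-1$. Thus all its local cohomology modules at $I_U$ vanish in degrees $e\ge s$. For such $e$, the degree $e$ part of each term is the space of global sections of the corresponding sheaf twisted by $e$, and this twisted sheaf has no higher cohomology. Consequently~\eqref{eq:complex} is exact in every degree $e\ge s$.

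Finally, $U$ is the largest flat and $g(U)=s$. So if $U\notin\tau$, the ideals $J_\tau$ and $J_{\tau\cup\{U\}}$ agree in every degree $e<s$; for $\tau=\emptyset$ both are zero there. In such a degree~\eqref{eq:complex} is the cone of an isomorphism, and is exact.
\end{proof}

For the standard facts on group cohomology used below, see~\cite{Brown}.

\begin{lem}\label{lem:cohomology}
Let $D$ be $d$-thin, and let $\Gamma=\fS_{a_1}\times\dots\times\fS_{a_r}$, where $a_1+\dots+a_r=n$. Write $a_l=pt_l+b_l$ with $0\le b_l<p$, and let $t=\sum_lt_l$. Then $H^i(\Gamma,D)=0$ in each of the following cases:
\begin{enumerate}[(i)]
\item $b_l>d$ for some $l$;
\item $i<(p-1-d)\,t$.
\end{enumerate}
\end{lem}

\begin{proof}
By Legendre's formula, the subgroup $\Gamma'=\prod_l\big((\fS_p\wr\fS_{t_l})\times\fS_{b_l}\big)$ has index prime to $p$ in $\Gamma$. So $H^i(\Gamma,D)$ embeds in $H^i(\Gamma',D)$. By the Hochschild--Serre spectral sequence, it suffices to find a normal subgroup of $\Gamma'$ whose cohomology with coefficients in $D$ vanishes in all degrees up to $i$.

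In case (i) take $\fS_{b_l}$. Its order is prime to $p$, and it fixes no nonzero vector of $D$, so all its cohomology vanishes.

In case (ii) take $(\fS_p)^t$. For $0\le j\le p-2$, let $P_j$ be the space of oriented $j$-chains of the simplex on $p$ letters. The stabilizer of a $j$-face is $\fS_{j+1}\times\fS_{p-j-1}$, of order prime to $p$, so $P_j$ is a projective $\F\fS_p$-module. As the simplex is acyclic, these modules are the initial terms of a projective resolution $P_\bullet$ of $\F$. Its $t$-th tensor power is a projective resolution of $\F$ for $(\fS_p)^t$.

In total degree less than $(p-1-d)t$, every summand $P_{j_1}\otimes\dots\otimes P_{j_t}$ has a factor $P_j$ with $j<p-1-d$. An oriented $j$-face is fixed by all permutations of the $p-j-1\ge d+1$ letters outside it. Thus the summand is spanned by vectors each of which is fixed by all permutations of some $d+1$ letters, and it has no nonzero homomorphism to $D$. So the cohomology vanishes in these degrees.
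\end{proof}

\begin{proof}[Proof of \refT{thm:tensor}]
The basis of $\F^n$ gives $S$ a $\Z^n$-grading and an action of $\fS_n$. Both are respected by~\eqref{eq:complex}. The part of $S$ of degree $(1,\dots,1)$ is $U^{\otimes n}$, and that of $J_\emptyset$ is $W$. Taking this part in \refL{lem:exact}, we obtain an exact sequence of $\F\fS_n$-modules
\[0\to U^{\otimes n}/W\to E^1\to E^2\to\cdots\to E^r\to0.\]
We show that
\begin{equation}\label{eq:ext}
\Ext^{j-1}_{\fS_n}(E^j,D)=0\quad\text{for }1\le j\le r.
\end{equation}

Let $\tau$ be a chain of $j$ flats, let $F$ be its largest member, and let $f=\dim F\ge j$. Choose a basis $e_1,\dots,e_r$ of $U$ in which each member of $\tau$ is spanned by an initial segment. The summand of $E^j$ indexed by $\tau$ has a basis consisting of the tensors $e_{l_1}\otimes\dots\otimes e_{l_n}$ that have fewer than $g(F')$ factors in $F'$ for every $F'\in\tau$. The group $\fS_n$ permutes this basis. An orbit is determined by the numbers $a_l$ of factors equal to $e_l$, and its stabilizer is $\Gamma=\fS_{a_1}\times\dots\times\fS_{a_r}$. By Shapiro's lemma, it contributes $H^{j-1}(\Gamma,D)$ to~\eqref{eq:ext}.

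We use the notation of \refL{lem:cohomology}. By case (i) we may assume that $a_l\le pt_l+d$ for every $l$. Since $a_1+\dots+a_f<g(F)\le kf$, we have
\[dr-kf<\sum_{l>f}a_l\le pt+d(r-f),\]
that is, $pt>(d-k)f$. By~\eqref{eq:room} it follows that $(p-1-d)t>f\ge j$, and case (ii) applies. This proves~\eqref{eq:ext}.

Let $B^j$ be the kernel of $E^j\to E^{j+1}$, where $E^{r+1}=B^{r+1}=0$. The short exact sequences $0\to B^j\to E^j\to B^{j+1}\to0$ and~\eqref{eq:ext} give injections
\[\Hom(B^1,D)\hookrightarrow\Ext^1(B^2,D)\hookrightarrow\cdots\hookrightarrow\Ext^r(B^{r+1},D)=0.\]
Since $B^1\cong U^{\otimes n}/W$, the theorem follows.
\end{proof}

\section{Relation between tensors and cycles}\label{sec:relation}

We now turn tensors into cycles. The matrix below represents the tensor product of a matroid with a uniform matroid, which was introduced into this coloring problem in~\cite{AGS}. What we need in addition is that its determinant can be completed to an essential cycle.

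\begin{thm}\label{thm:cycle}
Let $\cn$ be a matroid on $V\neq\emptyset$, representable over $\F$, with $\chi(\cn)\le p-2\sqrt p-1$. Then there are a set $V'\supseteq V$ and an essential cycle $z$ on $V'$ such that every coloring $c$ with $z(c)\ne0$ is $\cn$-proper on $V$.
\end{thm}

\begin{proof}
Let $u_1,\dots,u_s\in U=\F^r$ represent $\cn$, and let $k=\chi(\cn)$. Then $g(F)\le k\dim F$ for every subspace $F$. Put $d=k+\lfloor(p-1-k)/2\rfloor$ and $n=dr$. Since $p-1-k\ge2\sqrt p$, we have
\[(d-k)(p-1-d)=\big\lfloor(p-1-k)^2/4\big\rfloor\ge p,\]
so \refT{thm:tensor} applies.

Let $R$ be the space of polynomials in $x_1,\dots,x_n$ of degree at most $d-1$ in each variable. Let $\pi\in\fS_n$ act on $R$ by the substitution $x_i\mapsto x_{\pi(i)}$, followed by multiplication by $\sgn(\pi)$. A nonzero polynomial that is alternating in $d+1$ variables has degree at least $d$ in each of them, so $R$ is $d$-thin. Define a linear map $\sigma:U^{\otimes n}\to R$ by
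\[\sigma(w_1\otimes\dots\otimes w_n)=\det\begin{pmatrix}w_1&x_1w_1&\cdots&x_1^{d-1}w_1\\ \vdots&\vdots&&\vdots\\ w_n&x_nw_n&\cdots&x_n^{d-1}w_n\end{pmatrix},\]
where the $w_i$ are row vectors. It is a homomorphism of $\F\fS_n$-modules, and it has the following properties:
\begin{enumerate}[(a)]
\item\label{it:a} The determinant is unchanged when $1$ is added to all variables, since this multiplies the matrix on the right by a unipotent matrix.
\item\label{it:b} If the determinant is nonzero at $c\in\F_p^n$, then the vectors $w_i$ of each color are linearly independent, since a dependence among them is also a dependence among their rows.
\item\label{it:c} Let $T_0=e_1^{\otimes d}\otimes\dots\otimes e_r^{\otimes d}$, where $e_1,\dots,e_r$ is the standard basis. Then $\sigma(T_0)=\pm\prod_{l=1}^r\Delta(B_l)$, where $B_1,\dots,B_r$ are the consecutive blocks of $d$ variables.
\end{enumerate}
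Applying \refT{thm:tensor} to the $d$-thin module $R/\sigma(W)$, we get
\begin{equation}\label{eq:span}
\sigma(T_0)\in\sigma(W).
\end{equation}

Extend each block $B_l$ to a block $B_l'$ of $p-1$ variables by adding new ones. Let $V'$ be the set of all $(p-1)r$ variables, and let
\[Q=\prod_{l=1}^r\frac{\Delta(B'_l)}{\Delta(B_l)}.\]
This is a product of differences of variables. Its degree is $p-1-d$ in each old variable and $p-2$ in each new one. Together with~\eqref{it:a}, this shows that $Q\sigma(T)$ is an invariant cycle on $V'$ for every $T\in U^{\otimes n}$.

By~\eqref{it:c} and \refOb{ob:essential}, the cycle $Q\sigma(T_0)=\pm\prod_l\Delta(B'_l)$ is essential. Let $\lambda$ be an invariant functional that is nonzero on it. By~\eqref{eq:span}, $\lambda(Q\sigma(T))\ne0$ for one of the tensors $T=w_1\otimes\dots\otimes w_n$ that span $W$. So $z=Q\sigma(T)$ is essential. The vectors $u_1,\dots,u_s$ occur in $T$ at distinct positions, and we identify $V$ with the variables at these positions. The required property of $z$ now follows from~\eqref{it:b}.
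\end{proof}

\begin{proof}[Proof of \refT{thm:prime}]
By \refL{lem:modp} we may assume that $\cn$ is representable over an algebraically closed field $\F$ of characteristic $p$. Take $V'$ and $z$ from \refT{thm:cycle}. Let $X\subseteq V$ be a union of $p$ members of $\cm$. The matroid $\{I\subseteq V':I\cap X\in\cm\}$ has chromatic number at most $p$, so by \refT{thm:top} it has a proper coloring $c$ with $z(c)\ne0$. The color classes of $c$ partition $X$ into $p$ members of $\cm\cap\cn$. Now apply \refL{lem:monotone}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to avoid the loss caused by gaps between primes. We use the following consequence of Vinogradov's theorem with almost equal summands (see~\cite{MMS}).

\begin{thm}\label{thm:primes}
Every sufficiently large odd integer $q$ is a sum of three primes, each lying between $q/4$ and $q/2$.
\end{thm}

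\begin{proof}[Proof of \refT{thm:main}]
Let $k=\chi(\cn)$. By \refT{thm:prime}, any finite set of values of $k$ can be handled by increasing $C$, so we assume that $k$ is large.

By Bertrand's postulate there is an odd prime $\ell$ with $\sqrt k\le\ell\le2\sqrt k$. Let $a=\lceil k/\ell\rceil$, let $b$ be the odd number among $a+24$ and $a+25$, and let $q=\ell b$. Then $q$ is odd, $a\le\sqrt k+1$, and
\[k\le q\le k+26\ell\le k+52\sqrt k\le2k.\]
By \refT{thm:primes}, $q=p_1+p_2+p_3$ for primes with $q/4\le p_j\le k$. In view of \refL{lem:monotone}, it suffices to show that every union $X$ of $q$ members of $\cm$ is a union of $q$ members of $\cm\cap\cn$.

The matroids $\cm[X]^{(b)}$ and $\cn[X]^{(a)}$ have chromatic number at most $\ell$. By \refT{thm:step} there are partitions $(X_i)_{i\in\Z/\ell}$ and $(Y_i)_{i\in\Z/\ell}$ of $X$ with
\[X_i\in\cm^{(b)},\qquad Y_i\in\cn^{(a)},\qquad X_i\subseteq Y_{i-1}\cup Y_i.\]
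Split each of $X_0,\dots,X_{\ell-1}$ into $b$ members of $\cm$, and list the resulting $q$ sets in this order. Cut the list into three intervals of lengths $p_1,p_2,p_3$, and let $V_j$ be the union of the sets in the $j$-th interval. Then $\chi(\cm[V_j])\le p_j$.

The set $V_j$ is covered by at most $p_j/b+2$ consecutive sets $X_i$, and hence by at most $p_j/b+3$ of the sets $Y_i$. Since $p_j/b\ge\ell/4$, we get
\begin{align*}
\chi(\cn[V_j])&\le\Big(\frac{p_j}{b}+3\Big)a=p_j-\frac{p_j}{b}(b-a)+3a\\
&\le p_j-6\ell+3a\le p_j-3\sqrt k+3\le p_j-2\sqrt{p_j}-1.
\end{align*}
By \refT{thm:prime}, $V_j$ is a union of $p_j$ members of $\cm\cap\cn$. Thus $X=V_1\cup V_2\cup V_3$ is a union of $q$ of them, as required.
\end{proof}

\begin{remark}
The term $C\sqrt{\chi(\cn)}$ in \refT{thm:main} cannot be omitted. For every $k\ge2$ there are two real matroids with $\chi(\cm)=\chi(\cn)=k<\chi(\cm\cap\cn)$.
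\end{remark}

\begin{proof}
We add parallel edges to the well-known example on $K_4$ (see~\cite[Example 1.9]{ABJKZ}). Replace each of the three edges at one vertex $v$ by $k-1$ parallel edges, and let $\cn$ be the graphic matroid of the resulting graph. Its $3k$ edges split into $k$ spanning trees. Let $\cm$ be the partition matroid whose three parts, each of size $k$, come from the three perfect matchings of $K_4$.

A cover by $k$ members of $\cm\cap\cn$ would be a partition into triples. Every triple in $\cm\cap\cn$ is a star, so it contains either zero or two edges of the triangle that avoids $v$. This triangle has three edges, so no such partition exists.
\end{proof}

\small
\normalsize

\end{document}
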